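\documentclass[12pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{\thesubsubsection}{1em}{}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\Large THE LUSTERNIK--SCHNIRELMANN CATEGORY OF SIMPLICIAL COMPLEXES WITH SMALL MISSING FACES}
\author{Claude}
\date{Autonomous unpublished manuscript}
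\maketitle

\textbf{Abstract.}
We prove that a connected simplicial complex with $N$ vertices, whose missing faces have at most $k$ vertices, has Lusternik--Schnirelmann category $O(k^{12}\log^2N)$. For each fixed $k\geq 3$ the order $\log^2N$ is best possible. The theorem covers all clique and Vietoris--Rips complexes, for which the previous bound was of order $\sqrt N$. We deduce it from a result on arbitrary complexes: the inclusion of a connected complex into its $\varepsilon$-neighbourhood in the simplex has category $O(\varepsilon^{-12}\log^2N)$, whatever its dimension and number of facets.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic question of combinatorial topology is how many vertices a simplicial complex needs in order to carry a given homotopy type. One general source of lower bounds is the Lusternik--Schnirelmann category, which dominates the length of every nonzero cup product. We are therefore led to ask how large the category of a complex with $N$ vertices can be. The known general bound has order $\sqrt N$, whereas the best known examples reach only $\log^2N$. We close this gap for complexes with missing faces of bounded size.

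\subsubsection*{Setup and motivation.}
Let $K$ be a connected simplicial complex with vertex set $[N]=\{1,\dots,N\}$, where $N\geq2$. A \emph{missing face} of $K$ is a minimal subset of $[N]$ which is not a face. The complexes whose missing faces have two vertices are the flag, or clique, complexes. They include Vietoris--Rips complexes, order complexes and independence complexes of graphs. In general, the missing faces have at most $k$ vertices exactly when the Stanley--Reisner ideal is generated in degrees at most $k$.

The \emph{category} $\cat(f)$ of a map $f\colon Y\to X$ is the least $c$ such that $Y$ is covered by $c+1$ open sets on each of which $f$ is null-homotopic. The category of a space is that of its identity map. The usual way to bound it is to find a homotopy equivalent complex of small dimension. This cannot work here: the boundary of a cross-polytope is a flag sphere of dimension $N/2-1$. We have to control topology in all degrees, up to a constant multiple of $N$, at the same time.

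\subsubsection*{Main results.}
Logarithms are natural, and $C$ denotes an absolute constant.

\begin{theorem}\label{main}
Let $k\geq2$, and let $K$ be a connected simplicial complex with $N\geq2$ vertices whose missing faces have at most $k$ vertices. Then
\[
\cat|K|\leq Ck^{12}(\log N)^2.
\]
For each fixed $k\geq3$, the largest category of such a complex is $\Theta(\log^2N)$ as $N\to\infty$.
\end{theorem}

The hypothesis on missing faces is used only at the very end. Realise $|K|$ inside the simplex $\Delta$ of probability vectors on $[N]$, and write $x(S)=\sum_{v\in S}x_v$. Put
\[
\delta(x)\coloneqq\min_{F\in K}x([N]\setminus F),\qquad K_\varepsilon\coloneqq\{x\in\Delta\mid\delta(x)<\varepsilon\}.
\]
The function $\delta$ is the total variation distance to $|K|$.

\begin{theorem}\label{robust}
Let $K$ be any connected simplicial complex with $N\geq2$ vertices and let $0<\varepsilon\leq1$. Then
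\[
\cat\bigl(|K|\hookrightarrow K_\varepsilon\bigr)\leq C\varepsilon^{-12}(\log N)^2.
\]
\end{theorem}

We have not tried to optimise the exponent $12$. We emphasise that we do not obtain a polylogarithmic bound for $\cat|K|$ when the missing faces are unrestricted. Theorem \ref{main} gives one whenever their size is polylogarithmic in $N$.

\medskip
The proof climbs the Postnikov tower of $K_\varepsilon$ in $O(\log N)$ steps. At each step we fix a sample size $D$ and consider the points $x\in\Delta$ for which a sample of size $D$ from $x$ is close to $|K|$ on average. We prove two estimates for this region, both linear in $D$.
\begin{itemize}
\item It maps to the Postnikov section of $K_\varepsilon$ in a degree proportional to $D$.
\item It can be deformed towards a set of dimension $O(D\log^2N)$.
\end{itemize}
Since category is bounded by dimension divided by connectivity, a step costs $O(\log^2N)$. This alone would give $O(\log^3N)$. To remove the extra logarithm, we arrange that a point is expensive at a given step only if the deformation increases its entropy by a corresponding amount. The total entropy available over all the steps is $\log N$.

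\subsubsection*{Background.}
Arnoux and Marin \cite{AM} obtained quadratic lower bounds on vertex numbers from cup products. Working with the covering type of Karoubi and Weibel \cite{KW}, Govc, Marzantowicz and Pave\v si\'c \cite{GMP} proved that a complex of category $c$ has at least $(c+1)(c+2)/2$ vertices. This gives $\cat|K|=O(\sqrt N)$. We know of no earlier bound of smaller order, even for flag complexes.

The closest work is that of Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{FHMNV}. They show that, for every complex $K$, the map from $|K|$ to its $r$-th Postnikov section factors through a complex of dimension $2^{O(r^2)}\log^2N$. This controls products of classes of bounded degree. It gives no information once $r$ exceeds a constant multiple of $\sqrt{\log N}$, so it does not bound the category. Improving the subexponential construction of Adiprasito, Avvakumov and Karasev \cite{AAK}, they also triangulate $\RP^d$ with at most $2^{10\sqrt{d+1}}$ vertices. The lower bound in Theorem \ref{main} comes from these triangulations.

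We take from \cite{FHMNV} the idea of adding the entropy to a function on the simplex and counting the non-negative eigenvalues of the Hessian by a Frobenius norm. The bound of category by dimension over connectivity is classical \cite{CLOT}. Covers in which every point misses only a few members go back to Kolmogorov and Ostrand, and were applied to category by Dranishnikov \cite{Dra}. The new ingredients are the two estimates linear in $D$, and the flow which shares the entropy among all degrees.

\subsubsection*{Organisation.}
Section \ref{background} collects the standard facts we need. Section \ref{sampling} introduces a smoothing of $\delta$ and estimates its Hessian. The maps to the Postnikov tower are built in Section \ref{postnikov} and the flow in Section \ref{flow section}. We combine them in Section \ref{covers} to prove Theorem \ref{robust}. Theorem \ref{main} and its consequences are deduced in Section \ref{missing}.

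\section{Background}\label{background}

\subsection{Homotopy theory}

All target spaces below are connected and have the homotopy type of a CW complex, and hence of an absolute neighbourhood retract. So a map from a subset of $\RR^N$ which is null-homotopic on a compact set is null-homotopic on a neighbourhood of that set. In particular, we may use compact covers to bound the category.

\subsubsection*{Postnikov sections.}
For a connected space $X$ and $r\geq0$, the map $X\to P_rX$ is an isomorphism on $\pi_i$ for $i\leq r$, and $\pi_i(P_rX)=0$ for $i>r$. We set $P_\infty X=X$. The space $P_0X$ is contractible. We use two facts; see \cite[Chapter 4]{Hat}.
\begin{itemize}
\item For $r\leq r'\leq\infty$, the homotopy fibre of $P_{r'}X\to P_rX$ is $r$-connected.
\item If $(Y,Y')$ is an $(r+1)$-connected pair of spaces of CW homotopy type, then restriction $[Y,P_rX]\to[Y',P_rX]$ is a bijection.
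\end{itemize}

\subsection{Morse theory and flows}

\begin{lemma}[see \cite{Lau}]\label{morse}
Let $M$ be a compact manifold with boundary. Let $h$ be a Morse function on $M$ with no critical point on $\partial M$, such that $h|_{\partial M}$ is also Morse, and let $t$ be a regular value of both functions. Up to homotopy, $M$ is obtained from $\{h\leq t\}$ by attaching
\begin{enumerate}
\item a cell for each critical point of $h$ above the level $t$, of dimension equal to the index of $h$;
\item a cell for each critical point of $h|_{\partial M}$ above the level $t$ at which $h$ increases in the inward direction, of dimension equal to the index of $h|_{\partial M}$.
\end{enumerate}
\end{lemma}

The next statement is part of the centre manifold theorem, applied to the time-one map \cite[Theorem III.7]{Shu}.

\begin{lemma}\label{centre}
Let $z$ be a zero of a smooth vector field, and suppose that the linearisation at $z$ has $q$ eigenvalues with non-negative real part, counted with multiplicity. There are an open neighbourhood $U$ of $z$ and a $C^1$ submanifold of dimension $q$ which contains every point whose whole backward orbit lies in $U$.
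\end{lemma}

Finally, a generic one-parameter family of smooth functions has only non-degenerate and birth--death critical points \cite{Cer}. So any such family can be approximated, in the $C^2$ sense on a compact set, by one in which every member has isolated critical points.

\section{The sampled distance}\label{sampling}

\subsection{Construction}

The function $\delta$ is a minimum of linear functions, so it is concave. It also satisfies $|\delta(x)-\delta(y)|\leq\frac12\|x-y\|_1$. We smooth it by taking its Bernstein polynomials. Let $e_v$ denote the vertices of $\Delta$, and $\Delta^\circ$ its relative interior.

\begin{definition}
Let $D\geq1$ be an integer and $x\in\Delta$. Draw $v_1,\dots,v_D\in[N]$ independently with law $x$ and put $\hat x=(e_{v_1}+\dots+e_{v_D})/D$. We define
\[
\psi_D(x)\coloneqq\EE\,\delta(\hat x),\qquad R_D(x)\coloneqq\sum_v\frac{x_v}{\sqrt{1+Dx_v}}.
\]
\end{definition}

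The function $R_D$ is small when most of the mass of $x$ lies in atoms much larger than $1/D$. It decreases with $D$ and satisfies
\begin{equation}\label{R facts}
0\leq R_D\leq\min\bigl\{1,\sqrt{N/D}\bigr\},\qquad
\frac{\partial^2R_D}{\partial x_v^2}=-\frac{D(1+Dx_v/4)}{(1+Dx_v)^{5/2}}\leq-\frac{D}{4(1+Dx_v)^{3/2}}.
\end{equation}
Its mixed derivatives vanish, so its Hessian is negative definite.

\begin{lemma}\label{sandwich}
We have $0\leq\psi_D\leq\psi_{16D}\leq\delta\leq\psi_D+2R_D$.
\end{lemma}

\begin{proof}
The empirical measure of $16D$ samples is the average of $16$ empirical measures of $D$ samples, and its expectation is $x$. So the two middle inequalities follow from the concavity of $\delta$. For the last one, observe that
\[
\EE|\hat x_v-x_v|\leq\min\bigl\{2x_v,\sqrt{x_v/D}\bigr\}\leq\frac{\sqrt5\,x_v}{\sqrt{1+Dx_v}},
\]
and use the Lipschitz bound for $\delta$.
\end{proof}

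\subsection{The Hessian}

Hessians are taken with respect to the affine structure of $\Delta$. They are evaluated on tangent vectors, that is, on $u\in\RR^N$ with $\sum_vu_v=0$. A symmetric matrix $T$ \emph{represents} a Hessian if the latter equals $\sum T_{vw}u_vu'_w$ on tangent vectors $u,u'$. For $x\in\Delta^\circ$ we use the norm
\[
\|T\|_x^2\coloneqq\sum_{v,w}x_vx_wT_{vw}^2.
\]

\begin{proposition}\label{hessian}
Let $x\in\Delta^\circ$. The Hessian of $\psi_D$ at $x$ has the following properties.
\begin{enumerate}
\item It is represented by a matrix $T$ with $\|T\|_x^2\leq D/2$.
\item It is non-positive on every vector $e_v-e_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $\psi_1$ is linear, so assume $D\geq2$. Write $f(v_1,\dots,v_D)=\delta(\hat x)$ and $h(v,w)=\EE f(v,w,v_3,\dots,v_D)$. Differentiating the polynomial $\psi_D$ shows that $D(D-1)h$ represents its Hessian. Concavity of $\delta$ gives $h(v,v)-2h(v,w)+h(w,w)\leq0$, which is the second point.

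Now centre $h$ in both variables:
\[
h_0(v,w)\coloneqq h(v,w)-\EE h(v,v_2)-\EE h(v_1,w)+\EE h(v_1,v_2).
\]
The added terms vanish on tangent vectors, so $T=D(D-1)h_0$ also represents the Hessian. The random variables $h_0(v_i,v_l)$, for $i<l$, are the second order terms of the Hoeffding decomposition of $f$. They have mean zero, they are pairwise orthogonal, and
\[
\EE[f\,h_0(v_i,v_l)]=\EE[h_0(v_i,v_l)^2]=\|h_0\|_x^2.
\]
By Bessel's inequality, $\binom D2\|h_0\|_x^2\leq\Var f$. Changing one argument changes $f$ by at most $1/D$, so the Efron--Stein inequality \cite[Corollary 3.2]{BLM} gives $\Var f\leq1/(4D)$. Hence $\|T\|_x^2\leq2D(D-1)\Var f\leq D/2$.
\end{proof}

\section{Maps to the Postnikov tower}\label{postnikov}

From here until the end of Section \ref{covers} we fix $0<\varepsilon\leq1$ and write
\[
X\coloneqq K_\varepsilon,\qquad\theta\coloneqq\varepsilon/4,\qquad\gamma\coloneqq10^{-12}\theta^{10}.
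\]
Each point of $X$ is joined to $|K|$ by a segment in $X$, so $X$ is connected.

\subsection{A connectivity estimate}

\begin{definition}
For positive integers $D,D'$ with $D/16\leq D'\leq D$, put
\begin{align*}
\Omega(D,D')&\coloneqq\{x\in\Delta^\circ\mid\psi_D(x)+\theta R_{D'}(x)<2\theta\},\\
\Omega^\flat(D,D')&\coloneqq\{x\in\Omega(D,D')\mid R_{D'}(x)<\theta\}.
\end{align*}
\end{definition}

Since $R_D\leq R_{D'}$, Lemma \ref{sandwich} gives
\begin{equation}\label{flat in X}
\Omega^\flat(D,D')\subset X.
\end{equation}
The larger set $\Omega(D,D')$ may contain points far from $|K|$. We show that it nevertheless has the same homotopy type as $\Omega^\flat(D,D')$ in a range of degrees proportional to $D$.

\begin{lemma}\label{negative directions}
Assume $\gamma D\geq1$. For all sufficiently small $\beta>0$, the function
\[
G\coloneqq\psi_D+\theta R_{D'}-\beta\sum_v\log x_v
\]
has the following property. At each $x\in\Delta^\circ$ with $R_{D'}(x)\geq\theta/2$, its Hessian is negative definite on a subspace of dimension at least $\gamma D+2$.
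\end{lemma}

\begin{proof}
Let $S$ be the set of $v$ with $\theta/(8N)\leq x_v\leq16/(\theta^2D')$. The coordinates below this range contribute at most $\theta/8$ to $R_{D'}(x)$, and those above it contribute at most $\theta/4$. Hence $x(S)\geq\theta/8$, and the law $x$ conditioned on $S$ has atoms of size at most $2^{11}/(\theta^3D)$.

\medskip
Put $n=\lceil2\gamma D+4\rceil$, so that $n\leq7\gamma D$. Draw distinct elements $v_1,\dots,v_{2n}$ of $S$ one after another, each with probability proportional to $x$ among the elements not yet drawn. The elements already drawn never account for more than half of $x(S)$. So, whatever the earlier draws, the next one equals $v$ with probability at most $16x_v/\theta$. With $T$ as in Proposition \ref{hessian}, for $i\neq l$ we obtain
\[
\EE\,T_{v_iv_l}^2\leq(16/\theta)^2\|T\|_x^2\leq2^7D/\theta^2.
\]
Fix an outcome for which $\sum_{i\neq l}T_{v_iv_l}^2\leq2^9n^2D/\theta^2$.

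\medskip
The tangent vectors $u_i=e_{v_{2i-1}}-e_{v_{2i}}$, for $1\leq i\leq n$, have disjoint supports. Consider the matrix $\bigl(\Hess G(u_i,u_l)\bigr)$. Only $\psi_D$ contributes to its off-diagonal part $Q$, and each entry of $Q$ is a signed sum of four entries of $T$. Therefore
\[
\sum_{i,l}Q_{il}^2\leq2^{11}n^2D/\theta^2.
\]
On the diagonal, the contribution of $\psi_D$ is non-positive by Proposition \ref{hessian}. For $v\in S$ we have $1+D'x_v\leq17/\theta^2$, so by \eqref{R facts} the contribution of $\theta R_{D'}$ is at most $-\theta^4D/2272$. That of the last term of $G$ is at most $2\beta(8N/\theta)^2$. For small $\beta$, independently of $x$, every diagonal entry is thus at most $-\lambda$, where $\lambda=\theta^4D/2500$.

The number of eigenvalues of $Q$ which are at least $\lambda$ is bounded by
\[
\frac{2^{11}n^2D}{\theta^2\lambda^2}\leq2^{11}\cdot2500^2\cdot7\cdot10^{-12}\,n\leq\frac n2.
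\]
The Hessian of $G$ is negative definite on the span of the remaining eigenvectors, which has dimension at least $n/2\geq\gamma D+2$.
\end{proof}

\begin{proposition}\label{connectivity}
If $\gamma D\geq1$, then the pair $\bigl(\Omega(D,D'),\Omega^\flat(D,D')\bigr)$ is $\lfloor\gamma D\rfloor$-connected.
\end{proposition}

\begin{proof}
Take a map from a disc of dimension at most $\gamma D$ to $\Omega(D,D')$ which sends the boundary to $\Omega^\flat(D,D')$. Its image is compact. So we may choose a small $\beta$ and a regular value $t_0<2\theta$ of $G$ such that the image lies in $M=\{G\leq t_0\}$. This is a compact manifold with boundary contained in $\Omega(D,D')$.

Choose $t\in(\theta/2,\theta)$ with $R_{D'}<t$ on the image of the boundary of the disc. Approximate $R_{D'}$ on $M$, in the $C^2$ sense, by a function $h$ to which Lemma \ref{morse} applies at the level $t$. If the approximation is close enough, then $\Hess h$ is negative definite, the boundary of the disc maps to $\{h\leq t\}\subset\Omega^\flat(D,D')$, and $R_{D'}\geq\theta/2$ on $\{h\geq t\}$. In particular, Lemma \ref{negative directions} applies at each point of $\{h\geq t\}$.

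An interior critical point of $h$ above the level $t$ has index $\dim M$, which is at least $\gamma D+2$ by that lemma. At a boundary point which contributes a cell, we have $dh=-\mu\,dG$ with $\mu>0$. The Hessian of $h|_{\partial M}$ is then the restriction of $\Hess h+\mu\Hess G$ to a hyperplane, so its index is at least $\gamma D+1$. All the cells attached to $\{h\leq t\}$ therefore have dimension greater than $\gamma D$. Hence the disc can be deformed into $\{h\leq t\}$ relative to its boundary.
\end{proof}

\subsection{The compatible system of maps}

\subsubsection*{The scales.}
Put $D_j=16^j$, and let $J\geq1$ be least with $D_J>N/\theta^2$. Define
\[
r_j\coloneqq\max\{0,\lfloor\gamma D_j\rfloor-1\}\quad\text{for }0\leq j<J,\qquad r_J\coloneqq\infty.
\]
Then $r_0=0$, and
\begin{equation}\label{r bound}
r_{j-1}+1\geq\gamma D_{j-1}/2=\gamma D_j/32\qquad\text{for }1\leq j\leq J.
\end{equation}
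Write $X_j=P_{r_j}X$, with natural maps $\kappa_j\colon X_j\to X_{j-1}$. Finally, put $\Omega_j=\Omega(D_j,D_j)$ and, for $j\geq1$, put $\Omega'_j=\Omega(D_j,D_{j-1})$.

\begin{proposition}\label{maps}
There are maps $f_j\colon\Omega_j\to X_j$, for $0\leq j\leq J$, with the following properties.
\begin{enumerate}
\item We have $\Omega_J\subset X$, and $f_J$ is the inclusion.
\item For $j\geq1$ we have $\Omega'_j\subset\Omega_j\cap\Omega_{j-1}$, and $\kappa_jf_j\simeq f_{j-1}$ on $\Omega'_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{flat in X} there is a natural map $\Omega^\flat(D_j,D_j)\to X\to X_j$. We let $f_j$ be an extension of it to $\Omega_j$, up to homotopy. If $r_j=0$, then the target is contractible. If $1\leq r_j<\infty$, then the extension exists because the pair is $(r_j+1)$-connected by Proposition \ref{connectivity}. If $j=J$, then $R_{D_J}<\theta$ everywhere by \eqref{R facts}, so there is nothing to extend. This gives the first point.

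As $j$ grows, $\psi_{D_j}$ increases and $R_{D_j}$ decreases. This shows both that $\Omega'_j\subset\Omega_j\cap\Omega_{j-1}$ and that
\[
\Omega^\flat(D_j,D_{j-1})\subset\Omega^\flat(D_j,D_j)\cap\Omega^\flat(D_{j-1},D_{j-1}).
\]
So $\kappa_jf_j$ and $f_{j-1}$ are homotopic on $\Omega^\flat(D_j,D_{j-1})$. Either $X_{j-1}$ is contractible, or Proposition \ref{connectivity} shows that $\bigl(\Omega'_j,\Omega^\flat(D_j,D_{j-1})\bigr)$ is $(r_{j-1}+1)$-connected. In both cases the two maps are homotopic on $\Omega'_j$.
\end{proof}

\section{The entropy flow}\label{flow section}

\subsubsection*{Nested regions.}
We need some room to deform between one scale and the next. To create it, set
\[
\Psi_j\coloneqq\sum_{i=0}^j2^{j-i}\psi_{D_i}.
\]
Then $\Psi_j\geq\psi_{D_j}$ and $\Psi_j\geq2\Psi_{j-1}$. By Proposition \ref{hessian}, the Hessian of $\Psi_j$ at $x$ is represented by a matrix $T$ with
\begin{equation}\label{Psi hessian}
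\|T\|_x^2\leq\frac12\Bigl(\sum_{i=0}^j2^{j-i}4^i\Bigr)^2\leq2D_j.
\end{equation}
For small $\eta>0$, let $\Delta_\eta=\{x\in\Delta\mid x_v\geq\eta\text{ for all }v\}$, and define the compact sets
\[
M_j\coloneqq\{x\in\Delta_\eta\mid\Psi_j(x)\leq\theta/4\},\qquad M_j^+\coloneqq\{x\in\Delta_\eta\mid\Psi_j(x)\leq\theta/2\}.
\]
We have $M_j\subset M_j^+\subset\Omega_j$, and
\begin{equation}\label{nesting}
M_j^+\subset M_{j-1}\cap\Omega'_j\qquad\text{for }j\geq1.
\end{equation}

\subsubsection*{The flow.}
Let $H(x)=-\sum_vx_v\log x_v$ be the entropy, and put $\Lambda=1+\log N$. We have $0\leq H\leq\log N$, and the Hessian of $H$ at $x$ is $-I_x$, where $I_x(u)=\sum_vu_v^2/x_v$.

Our flow acts on pairs $(x,a)$, where $a$ is an auxiliary variable which never decreases. The variable $a$ gives a lower bound for the entropy gained and an upper bound for the dimension of the limit set. These are the two points of the next proposition.

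\begin{proposition}\label{flow}
Let $1\leq j\leq J$ and let $\eta$ be sufficiently small. There are a compact set $W$ with $M_j\times\{0\}\subset W\subset M_j^+\times[0,1]$ and a continuous semiflow $\varphi_t\colon W\to W$, for $t\geq0$, with the following properties.
\begin{enumerate}
\item If $x\in M_j$ and $\varphi_t(x,0)=(x',a)$, then $H(x')\geq H(x)+8\Lambda a^2-1/(2\Lambda)$.
\item Let $B=\bigcap_{t\geq0}\varphi_t(W)$. For each $a_0\geq0$, the set $B\cap\{a\leq a_0\}$ has Hausdorff dimension at most
\[
q(a_0)\coloneqq2^{17}\theta^{-2}D_j(1+\Lambda^2a_0^2).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Put $p=4\Psi_j/\theta-1$. Inside $\Delta_\eta$, the sets $M_j$ and $M_j^+$ are given by $p\leq0$ and $p\leq1$. Choose a smooth convex function $b\colon\RR\to[0,\infty)$ which vanishes on $(-\infty,0]$ and has $b(1/2)=1/4$. Define
\[
E(x,a)\coloneqq H(x)-8\Lambda a^2-8\Lambda\,b\bigl(p(x)-a\bigr).
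\]
Let $\nabla_x$ denote the Euclidean gradient within the affine hull of $\Delta$. If $x\in\Delta_\eta$ and $x_v=\eta$, then the $v$-th component of $\nabla_xH$ is
\[
\frac1N\sum_w\log\frac{x_w}{\eta}\geq\frac1N\log\frac1{N\eta}.
\]
The other terms of $E$ have bounded gradient on $\Delta\times[0,1]$. So, for small $\eta$ and all $a\in[0,1]$, the vector $\nabla_xE$ points strictly into $\Delta_\eta$ along its boundary.

Choose a smooth perturbation $\widetilde E$ of $E$ such that each $\widetilde E(\cdot,a)$ has finitely many critical points in $\Delta_\eta$. We take it so close to $E$ on $\Delta_\eta\times[0,1]$ that $\nabla_x\widetilde E$ still points inwards and
\[
|\widetilde E-E|\leq\frac1{4\Lambda},\qquad|\partial_a\widetilde E-\partial_aE|\leq1,\qquad\Hess_x\widetilde E\leq\Hess_xE+\tfrac12I_x.
\]
Let $W$ be the subset of $\Delta_\eta\times[0,1]$ on which $\widetilde E\geq-1/(4\Lambda)$. It contains $M_j\times\{0\}$, where $E=H\geq0$. On $W$ we have $E\geq-1/2$, and hence $a^2+b(p-a)<1/8$. So $a<1/2$ and $p-a<1/2$ on $W$, which shows that $W\subset M_j^+\times[0,1/2)$.

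Choose a smooth function $\chi$ which vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. Let $\varphi_t$ be the flow of
\[
\dot x=\nabla_x\widetilde E,\qquad\dot a=\chi(\partial_a\widetilde E).
\]
Along this flow $a$ does not decrease, and $\widetilde E$ has positive derivative away from the zeros of the vector field. Thus $W$ is invariant in forward time. If $x\in M_j$ and $\varphi_t(x,0)=(x',a)$, then
\[
H(x')-8\Lambda a^2\geq E(x',a)\geq E(x,0)-\frac1{2\Lambda}=H(x)-\frac1{2\Lambda}.
\]
This proves the first point.

\medskip
\emph{The zeros of the vector field.} Let $(x,a)\in W$ be a zero, and put $\mu=8\Lambda\,b'(p(x)-a)\geq0$. We have $\partial_aE=\mu-16\Lambda a$ and $\partial_a\widetilde E\leq0$. Hence $\mu\leq1+16\Lambda a$, and so $\mu^2\leq2^9(1+\Lambda^2a^2)$. Since $b$ is convex,
\[
\Hess_x\widetilde E\leq-\tfrac12I_x-\mu\Hess p.
\]
Substitute $u_v=\sqrt{x_v}\,y_v$. Then $I_x$ becomes the standard form $\sum y_v^2$. By \eqref{Psi hessian}, the form $\mu\Hess p$ becomes the restriction of a form on $\RR^N$ whose squared eigenvalues sum to at most $32\mu^2D_j/\theta^2$. At most $128\mu^2D_j/\theta^2$ of these eigenvalues have absolute value at least $1/2$. The number of non-negative eigenvalues of $\Hess_x\widetilde E$, which does not depend on the inner product, is therefore at most $2^{16}\theta^{-2}D_j(1+\Lambda^2a^2)$.

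As $\chi'$ vanishes on $(-\infty,0]$, the last row of the linearised vector field is zero. Its eigenvalues are those of $\Hess_x\widetilde E$ together with $0$. So at most $q(a)$ of them have non-negative real part.

\medskip
\emph{The set $B$.} The backward orbit of a point of $B\cap\{a\leq a_0\}$ stays in the compact set $W\cap\{a\leq a_0\}$. Its limit set is connected and invariant, and both $\widetilde E$ and $a$ are constant on it. The limit set thus consists of zeros with the same value of $a$. There are finitely many of these, so the backward orbit converges to a single zero.

The zeros in $W\cap\{a\leq a_0\}$ form a compact set. Cover it by finitely many of the neighbourhoods given by Lemma \ref{centre}, and let $Y$ be the union of the corresponding submanifolds. Each of them has dimension at most $q(a_0)$. Every backward orbit as above eventually remains in one of these neighbourhoods, so
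\[
B\cap\{a\leq a_0\}\subset\bigcup_{n=0}^\infty\varphi_n(Y\cap W).
\]
The maps $\varphi_n$ are smooth, and the second point follows.
\end{proof}

\section{Constructing categorical covers}\label{covers}

\subsection{Dual skeleta in general position}

Let $L\subset\Delta$ be a compact polyhedron with a fixed linear triangulation. Write $\lambda_z$ for the barycentric coordinate of the vertex $z$, and fix an integer $r\geq0$. Given real weights $w=(w_z)$, let $Z(w)$ be the compact set of $x\in L$ for which the largest of the numbers $e^{w_z}\lambda_z(x)$ is attained at least $r+2$ times.

\begin{lemma}\label{general position}
The sets $Z(w)$ have the following properties.
\begin{enumerate}
\item The inclusion $L\setminus Z(w)\hookrightarrow L$ is homotopic to a map into the $r$-skeleton.
\item Let $L_1,\dots,L_m$ be such polyhedra, and let $S\subset\Delta$ have Hausdorff dimension less than $s(r+1)$, where $s$ is a positive integer. For almost all weights $w^1,\dots,w^m$ on these polyhedra, no point of $S$ lies in $s$ of the sets $Z(w^i)$.
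\end{enumerate}
\end{lemma}

\begin{proof}
For $x\notin Z(w)$, subtract from each number $e^{w_z}\lambda_z(x)$ the $(r+2)$-th largest of them, taken to be zero if there are fewer than $r+2$ vertices. Keep the positive parts and normalise. The result depends continuously on $x$, has at most $r+1$ nonzero coordinates, and lies in the smallest simplex containing $x$. A linear homotopy gives the first point.

For the second, fix $s$ indices $i$ and, for each of them, distinct vertices $z_0,\dots,z_{r+1}$ of $L_i$. If the maxima at $x$ are attained at these vertices, then the corresponding barycentric coordinates are positive and
\[
w^i_{z_l}-w^i_{z_0}=\log\lambda_{z_0}(x)-\log\lambda_{z_l}(x)\qquad\text{for }1\leq l\leq r+1.
\]
The right hand sides form a map to $\RR^{s(r+1)}$ which is locally Lipschitz on its domain, so the image of $S$ has measure zero. The left hand sides form a surjective linear function of the weights. Each of the finitely many choices of indices and vertices therefore excludes a set of weights of measure zero.
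\end{proof}

\subsection{The induction over scales}

Fix $\eta$ so small that Proposition \ref{flow} holds for all $j$ and that $2^{J+1}N\eta\leq\theta/4$. Put $A=2^{22}\theta^{-2}\gamma^{-1}$. By \eqref{r bound}, the function $q$ at the $j$-th scale satisfies
\begin{equation}\label{q bound}
q(a)\leq A(r_{j-1}+1)(1+\Lambda^2a^2).
\end{equation}

\begin{proposition}\label{induction}
Let $m\geq1$ and $0\leq j\leq J$. There are compact sets $V_1,\dots,V_m\subset M_j$ such that $f_j$ is null-homotopic on each $V_i$ and, for all $x\in M_j$,
\[
\#\{i\mid x\notin V_i\}\leq A\Lambda\bigl(\log N-H(x)\bigr)+3Aj.
\]
\end{proposition}

\begin{proof}
The space $X_0$ is contractible, so for $j=0$ we take $V_i=M_0$. Now let $j\geq1$, let $V_1,\dots,V_m\subset M_{j-1}$ be the sets for $j-1$, and write $r=r_{j-1}$.

\medskip
\emph{Lifting the null-homotopies.} By \eqref{nesting}, the compact set $V_i\cap M_j^+$ lies in the open set $\Omega'_j$. Choose a triangulated compact polyhedron $L_i$, with $V_i\cap M_j^+\subset L_i\subset\Omega'_j$, on which $f_{j-1}$ is null-homotopic. By Proposition \ref{maps}, the map $\kappa_jf_j$ is null-homotopic on $L_i$. So $f_j|_{L_i}$ factors up to homotopy through the $r$-connected homotopy fibre of $\kappa_j$, and is null-homotopic on the $r$-skeleton of $L_i$. By Lemma \ref{general position}, it is null-homotopic on $L_i\setminus Z_i$, where $Z_i=Z(w^i)$ for any weights $w^i$.

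\medskip
\emph{Choosing the weights.} Take $W$, $\varphi_t$ and $B$ from Proposition \ref{flow}. For each integer $s$ with $A+1<s\leq m$, define $a_s>0$ by
\[
A(1+\Lambda^2a_s^2)=s-1.
\]
By \eqref{q bound}, the projection of $B\cap\{a\leq a_s\}$ to $\Delta$ has Hausdorff dimension at most $(s-1)(r+1)$. By Lemma \ref{general position} we may choose the weights so that, for each such $s$, no point of this projection lies in $s$ of the sets $Z_i$.

Let $U_i^n$ be the open $1/n$-neighbourhood of $Z_i$. The compact sets
\[
\bigl\{(x,a)\in\varphi_n(W)\bigm|a\leq a_s\text{ and }x\in\overline{U_i^n}\text{ for at least }s\text{ indices }i\bigr\}
\]
decrease with $n$ and have empty intersection. Fix $n$ so large that they are empty for every $s$ in our range. For $x\in M_j$, write $\varphi_n(x,0)=(\rho(x),a(x))$. If $\rho(x)$ lies in exactly $s$ of the sets $U_i^n$, then either $s\leq A+1$ or $a(x)>a_s$. In both cases,
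\begin{equation}\label{new losses}
\#\{i\mid\rho(x)\in U_i^n\}\leq A+1+A\Lambda^2a(x)^2.
\end{equation}

\medskip
\emph{The new sets.} Put $V'_i=\rho^{-1}(V_i\setminus U_i^n)$, a compact subset of $M_j$. The flow gives a homotopy from the inclusion of $M_j$ to $\rho$ inside $M_j^+\subset\Omega_j$, and $\rho(V'_i)\subset L_i\setminus Z_i$. Hence $f_j$ is null-homotopic on $V'_i$.

Let $x\in M_j$. Then $\rho(x)\in M_{j-1}$ by \eqref{nesting}. The induction hypothesis and the first point of Proposition \ref{flow} give
\[
\#\{i\mid\rho(x)\notin V_i\}\leq A\Lambda\bigl(\log N-H(x)\bigr)-8A\Lambda^2a(x)^2+\frac A2+3A(j-1).
\]
We add \eqref{new losses} to this inequality. The terms in $a(x)^2$ have non-positive sum, and $A/2+A+1\leq3A$. So the sets $V'_i$ satisfy the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{robust}]
The open stars of the vertices show that the category is less than $N$. So we may assume $\varepsilon\geq1/N$, and then $J=O(\log N)$.

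Apply Proposition \ref{induction} with $j=J$ and $m=\lfloor A\Lambda\log N+3AJ\rfloor+1$. Each point of $M_J$ misses fewer than $m$ of the sets $V_i$, so these sets cover $M_J$. By Proposition \ref{maps}, each inclusion $V_i\hookrightarrow X$ is null-homotopic.

For $x\in|K|$, put $\iota(x)=(1-N\eta)x+\eta(1,\dots,1)$. Then $\delta(\iota(x))\leq N\eta$, so Lemma \ref{sandwich} gives $\Psi_J(\iota(x))\leq2^{J+1}N\eta\leq\theta/4$. Thus $\iota$ maps $|K|$ to $M_J$, and it is linearly homotopic in $X$ to the inclusion. The compact sets $\iota^{-1}(V_i)$ now show that
\[
\cat(|K|\hookrightarrow X)\leq A\Lambda\log N+3AJ.
\]
Since $A=O(\varepsilon^{-12})$, this proves the theorem.
\end{proof}

\section{Complexes with small missing faces}\label{missing}

\subsection{The sharp bound}

\begin{lemma}\label{retraction}
Suppose that every missing face of $K$ has at most $k$ vertices. Then there is a map $K_{1/k}\to|K|$ whose restriction to $|K|$ is homotopic to the identity.
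\end{lemma}

\begin{proof}
The space $K_{1/k}$ is covered by the open sets $\{x\mid x([N]\setminus F)<1/k\}$, for $F\in K$. Let $(\phi_F)$ be a subordinate partition of unity, and put
\[
g_v(x)=\sum_{F\not\ni v}\phi_F(x).
\]
A missing face $S$ is contained in no face $F$, so $\sum_{v\in S}g_v(x)\geq1$. As $|S|\leq k$, some $v\in S$ has $g_v(x)\geq1/k$. It follows that $\{v\mid g_v(x)<1/k\}$ is a face of $K$. Moreover,
\[
\sum_vx_vg_v(x)=\sum_F\phi_F(x)\,x([N]\setminus F)<1/k,
\]
so this face contains a vertex $v$ with $x_v>0$. We may therefore normalise the vector with coordinates $x_v\max\{0,1/k-g_v(x)\}$ to obtain a point of $|K|$, depending continuously on $x$. If $x\in|K|$, this point lies in the smallest simplex containing $x$, and the linear homotopy stays in $|K|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{retraction}, a subset of $|K|$ which is null-homotopic in $K_{1/k}$ is null-homotopic in $|K|$. The upper bound follows from Theorem \ref{robust} with $\varepsilon=1/k$.

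For the lower bound, let $N$ be large and put $d=\lfloor(\log_2N)^2/100\rfloor-1$. By \cite{FHMNV} there is a triangulation $K'$ of $\RP^d$ with at most $N$ vertices. After subdividing facets we may assume that it has exactly $N$. Let $K$ consist of the sets all of whose subsets with at most three elements are faces of $K'$. Then $K$ contains $K'$ and its missing faces have at most three vertices. The two complexes have the same $2$-skeleton, so the generator of $H^1(K';\mathbb F_2)$ extends to a class on $K$. The $d$-th power of this class is nonzero on $K'$, and hence on $K$. Therefore $\cat|K|\geq d$.
\end{proof}

\subsection{Consequences}

\begin{corollary}
There are absolute constants $C,c>0$ for which the following hold.
\begin{enumerate}
\item Let $K$ be as in Theorem \ref{main}. Its cup length, for classes of arbitrary positive degrees and with any coefficient ring, is at most $Ck^{12}(\log N)^2$. The same is true of its topological complexity.
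\item Each component of a Vietoris--Rips complex of $N\geq2$ points, in any metric space and at any scale, has category at most $C(\log N)^2$.
\item Each component of the nerve of $N\geq2$ convex sets in $\RR^n$ has category at most $C(n+1)^{12}(\log N)^2$.
\item A flag complex homotopy equivalent to a product of $n$ spheres, of arbitrary positive dimensions, has at least $\exp(c\sqrt n)$ vertices.
\end{enumerate}
\end{corollary}

\begin{proof}
The cup length is at most the category \cite{CLOT}, and the normalised topological complexity is at most twice the category \cite{Far}. This gives the first point, and the fourth follows from it. Vietoris--Rips complexes are flag. By Helly's theorem, the missing faces of a nerve of convex sets in $\RR^n$ have at most $n+1$ vertices. These conditions pass to connected components, so Theorem \ref{main} gives the second and third points.
\end{proof}

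\begin{remark}
Two questions are left unanswered here. The first is whether $\cat|K|=O(\log^2N)$ holds with no condition on the missing faces. Lemma \ref{retraction} fails in that generality: if $K$ is the boundary of $\Delta$, then $K_\varepsilon=\Delta$ as soon as $\varepsilon>1/N$. The second is whether flag complexes attain the order $\log^2N$, since our examples use missing triangles.
\end{remark}

\end{document}
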